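\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\IC}{IC}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\rem}{\refstepcounter{theorem}\paragraph{Remark \thetheorem}}
\newcommand{\proof}{\paragraph{Proof}}

\begin{document}

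\title{Finiteness of local types in the moduli of\\
perverse sheaves and regular holonomic $\D$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{Mathematics Subject Classification: 14D20, 14F10, 14F35, 32S60}

\begin{abstract}
Semisimple perverse sheaves of bounded rank on a stratified complex
variety move in positive dimensional families. We show that they
nevertheless have only finitely many Ext algebras and finitely many
versal deformation rings, over any algebraically closed coefficient
field of characteristic other than $2$. This remains true after any
fixed sequence of the six operations has been applied to them. In
characteristic zero their derived endomorphism algebras are also finite
in number, and so the moduli spaces have finitely many analytic germs,
each a weighted homogeneous cone. The proof rests on a general theorem:
a Galois invariant constructible equivalence relation on irreducible
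local systems has finitely many classes.
\end{abstract}

\tableofcontents

\section{Introduction}

Moduli spaces for integrable connections and for local systems on a
nonsingular projective variety were constructed by Simpson [S2].
Regular holonomic $\D$-modules and perverse sheaves singular along a
smooth divisor were treated by Nitsure and Sabbah [N-S], and the case of
normal crossings by Nitsure [N], who compares the two moduli by a
Riemann-Hilbert morphism. Moduli of perverse sheaves for general
stratifications are given by [G-M-V], [H-P-T] and [La].

Our knowledge of the singularities of such spaces comes from Hodge
theory, and mostly concerns local systems. On a compact K\"ahler
manifold the deformations of a semisimple complex local system form a
quadratic cone ([G-M], [S1]). On an open variety, Kapovich and Millson
[K-M] found weighted homogeneous cones at representations with finite
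image, and showed that for arbitrary finitely presented groups there is
essentially no restriction. Pridham [P] obtained gradings from the
weights of Frobenius. Bakker, Brunebarbe and Tsimerman [B-B-T] have put
a mixed twistor structure on the versal deformation ring of every
complex local system. Each of these results describes one point at a
time, and needs coefficients of characteristic zero.

Here we determine how the local structure varies with the point. We do
so for perverse sheaves with arbitrary singularities, and we allow
coefficients of positive characteristic, for which there is no theory of
weights and the decomposition theorem fails.

Let $X$ be any complex variety with an algebraic Whitney stratification,
and let $k$ be an algebraically closed field. A semisimple perverse
sheaf of $k$-vector spaces, constructible for this stratification, is a
sum $P=\bigoplus_i\IC(\ov{U_i},L_i)$ where $L_i$ is an irreducible local
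system on a stratum $U_i$. We call $\sum_i{\rm rank}\,L_i$ the
{\bf rank} of $P$. Fixing the characteristic cycle, or the numerical
type in the sense of [N], bounds the rank. The local structure of the
moduli at $P$ is governed by the dg algebra $\RHom(P,P)$. For $P$ of
bounded rank we prove the following.

\medskip
{\bf (A)} If ${\rm char}\,k\ne2$, then up to isomorphism there are only
finitely many graded algebras $\Ext^*(P,P)$, and only finitely many
versal deformation rings of the $P$. All of them are defined over the
algebraic closure of the prime field. The same holds for the complexes
obtained from the $P$ by any fixed sequence of the six operations
(Theorem \ref{main}).

\medskip
{\bf (B)} If ${\rm char}\,k=0$, then there are only finitely many dg
algebras $\RHom(P,P)$ up to quasi-isomorphism. Hence the categories of
regular holonomic $\D$-modules with a prescribed finite set of
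composition factors, of bounded total rank, fall into finitely many
equivalence classes (Theorem \ref{zero}).

\medskip
{\bf (C)} The moduli scheme of complex perverse sheaves of a given
numerical type is a finite union of submanifolds along which it is
locally analytically trivial, and each of its germs is a weighted
homogeneous cone (Theorem \ref{moduli}).

\medskip
For complex local systems on a nonsingular projective variety, the
finiteness in (A) and (B) can be deduced quickly from Simpson's
formality theorem. For complex local systems in general, weighted
homogeneity can be read off from [B-B-T]. The new content lies in the
finiteness for general $X$ and $P$, and above all in positive
characteristic.

The arithmetic framework is that of Drinfeld's paper [Dr] on Kashiwara's
conjecture. From it we take the use of de Jong's conjecture, proved by
Gaitsgory [G], and the device of completing a Galois stable
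constructible set at a smooth point. Galois actions on deformation rings
are also studied in [E-K] and [Li], and the constructibility of sheaf
operations in [B-W]. What we add is that Frobenius, having only isolated
periodic points, cannot leave any nonconstant function invariant. A
modulus of Ext algebras or of singularities would be such a function.

Section 2 defines the invariants and shows that they vary constructibly.

Section 3 proves the finiteness theorem for Galois invariant equivalence
relations.

Section 4 deduces (A), with the help of Artin approximation.

Section 5 combines (A) with weights to obtain (B).

Section 6 gives (C), and a restriction on the fundamental groups of
normal varieties.

\section{Preliminaries on local types}

A variety is a reduced separated scheme of finite type. Sheaves on
complex varieties are in the euclidean topology unless we say otherwise,
and are algebraically constructible. The letter $k$ denotes an
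algebraically closed field, and $k_0\subset k$ the algebraic closure of
its prime field.

\subsection{Minimal models and versal rings}

We recall some standard facts, for which see [Ke] and [Se]. They concern
associative algebras and involve no denominators, so they hold in all
characteristics.

Let $A$ be a dg $k$-algebra whose total cohomology $H$ is finite
dimensional. It has a minimal $A_\infty$-model $m=(m_2,m_3,\ldots)$,
where $m_j:H^{\otimes j}\to H$ has degree $2-j$. The isomorphism class
of $m$ determines $A$ up to quasi-isomorphism, and conversely. We regard
$m$ as a coderivation of the tensor coalgebra of $H[1]$.

Let $G_n$ be the algebraic group of automorphisms of the graded
coalgebra $\bigoplus_{1\le j\le n}H[1]^{\otimes j}$. Thus $G_1=GL(H)$ is
the group of linear automorphisms of degree zero, and $G_{n+1}\to G_n$
is surjective with unipotent kernel. The group $G_n$ acts on the affine
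space of tuples $m^{\le n}=(m_2,\ldots,m_n)$.

\begin{definition}\rm
For $n\ge2$, the {\bf $n$-type} of $A$ consists of the graded dimension
of $H$ and the $G_n$-orbit of $m^{\le n}$. Types over two different
fields are compared in a common algebraically closed extension.
\end{definition}

The $2$-type is the isomorphism class of the graded algebra $H$.

The {\bf versal ring} $R(A)$ is the ring of the formal subscheme of
$H^1$, completed at $0$, which is defined by
$\sum_{j\ge2}m_j(y,\ldots,y)=0$. Its quotient $R(A)/\m^{n+1}$ depends
only on the $n$-type. If $A$ is finite dimensional and $C^1\subset A^1$
is a complement of $dA^0$, then $R(A)$ is also the completed local ring
at $0$ of the scheme
\begin{equation}\label{slice}
\{\,x\in C^1 : dx+x^2=0\,\}.
\end{equation}
For a bounded constructible complex $P$ we put $A(P)=\RHom(P,P)$ and
$R(P)=R(A(P))$. When $P$ is a sheaf or a perverse sheaf, $R(P)$ is the
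hull of its deformation functor on Artin local $k$-algebras.

\begin{lemma}\label{ml}
(1) Two minimal models over $k$ having the same $n$-type for all $n$ are
isomorphic.

(2) Two complete noetherian local $k$-algebras with residue field $k$,
which are isomorphic modulo $\m^n$ for all $n$, are isomorphic.

(3) In either case, an isomorphism exists over $k$ if one exists over an
extension field.
\end{lemma}

\proof Let $I_n$ be the set of isomorphisms at level $n$. It is a torsor
under the $k$-points of an algebraic group. For $N\ge n$, the images of
the $I_N$ in $I_n$ form a decreasing sequence of cosets of closed
subgroups, so they stabilize. The stable images form an inverse system
with surjective maps, whose limit is nonempty. This gives (1) and (2).
Since $I_n$ is the set of $k$-points of a scheme of finite type, (3)
follows.

\subsection{Constructions on irreducible local systems}

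Fix nonsingular connected complex varieties $U_1,\ldots,U_s$ with base
points, and positive integers $r_1,\ldots,r_s$. Let $\wt M$ be the
scheme over $\Z$ of tuples of absolutely irreducible representations
$\pi_1(U_i)\to GL_{r_i}$. Let $M$ be its quotient by the free action of
$\prod PGL_{r_i}$. Both are of finite type, and $M(k)$ is the set of
isomorphism classes of tuples $L=(L_1,\ldots,L_s)$ of irreducible local
systems of these ranks.

\begin{definition}\rm
A {\bf construction} $\Phi$ is a fixed finite sequence of operations
which starts from $L_1,\ldots,L_s$. Each step applies one of
$$\oplus,\quad [a],\quad \tau_{\le a},\quad \otimes,\quad
R{\cal H}om,\quad f^*,\quad f^!,\quad Rf_*,\quad Rf_!$$
to complexes already obtained, where $a$ is a fixed integer and $f$ a
fixed morphism of complex varieties. The last complex is denoted by
$\Phi(L)$.
\end{definition}

\begin{example}\label{ic}\rm
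Let the $U_i$ be strata of a Whitney stratification of $X$, with
repetitions allowed. By Deligne's formula ([B-B-D], 2.1.11),
$L\mapsto\bigoplus_i\IC(\ov{U_i},L_i)$ is a construction. All semisimple
perverse sheaves of rank at most a given number arise from finitely many
choices of the $U_i$ and $r_i$.
\end{example}

From now on $\Phi$ is fixed. For a geometric point $x$ of $M$ or $\wt M$
representing $L$, we write $A_x=A(\Phi(L))$ and $R_x=R(\Phi(L))$. We
write $x\sim_ny$ if $A_x$ and $A_y$ have the same $n$-type.

\subsection{Families}

\begin{lemma}\label{family}
Let $S$ be an integral scheme of finite type over $\Z$ or over $k$, with
a morphism to $\wt M$. There are a dense open
$\spec\Lambda\subset S$ and a dg $\Lambda$-algebra $B$, free of finite
rank, such that

(1) $B\otimes_\Lambda k(x)$ is quasi-isomorphic to $A_x$ for every
geometric point $x$ of $\spec\Lambda$, and

(2) the cocycles and the coboundaries of $B$ are free direct summands,
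with free cohomology.

Consequently the $A_x$ have minimal models $m_x$ on a fixed graded
space, whose coefficients are regular functions of $x$.
\end{lemma}

\proof Take $\Lambda$ regular, and apply $\Phi$ to the universal local
systems of $\Lambda$-modules. This produces bounded constructible
complexes with perfect stalks. Derived change of the coefficient ring
commutes with $f^*$, $Rf_!$ and $\otimes$. It commutes with Verdier
duality, whose stalks are the duals of $R\Gamma_c$ of small
neighbourhoods. Hence it commutes with $Rf_*$, $f^!$ and $R{\cal H}om$.

Each of our finitely many complexes has finitely many strata. After
inverting one nonzero element of $\Lambda$, all their cohomology sheaves
therefore have free stalks. Change of coefficients then commutes with
the truncations too. We obtain a complex over $\Lambda$ whose fiber at
each $x$ is the corresponding $\Phi(L)$.

Extend this complex by zero to a compactification, which does not change
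its derived endomorphisms, and choose a finite triangulation adapted to
it. Complexes constructible for the triangulation form the bounded
derived category of modules over the finite poset of simplices ([K-S],
8.1.11). Represent our complex by a bounded complex $Q$ of finitely
generated projective modules over this poset, and let
$B=\Hom^\bullet(Q,Q)$. Then (1) holds. A further localization makes $B$
free and gives (2). By (2), the transfer of the product to the
cohomology can be carried out over $\Lambda$.

\begin{proposition}\label{constr}
The relation $\sim_n$ is defined by a constructible subset of
$M\times_\Z M$.
\end{proposition}

\proof By noetherian induction, $\wt M$ is a finite union of locally
closed subschemes as in lemma \ref{family}. On the product of two of
them the graded dimensions are constant. If these agree, the relation
says that some $g\in G_n$ carries $m_x^{\le n}$ to $m_y^{\le n}$. This
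set, and its image in $M\times_\Z M$, are constructible by Chevalley's
theorem.

\section{Galois invariant equivalence relations}

Section 3.1 recalls the Galois action and the arithmetic input. Section
3.2 contains a lemma on power series, from which the finiteness theorem
is derived in section 3.3.

\subsection{The Galois action}

Let $K\subset\C$ be a finitely generated field over which the $U_i$,
their base points, and the morphisms occurring in $\Phi$ are defined.
Put $\Gamma=\Aut(\C/K)$. It acts on the \'etale fundamental groups of
the $U_i$, through ${\rm Gal}(\ov K/K)$.

Let $O$ be a complete noetherian local ring with finite residue field.
Then $M(O)$ is the set of isomorphism classes of tuples of local systems
of free $O$-modules with absolutely irreducible reductions ([Dr], 2.1).
As $GL_r(O)$ is profinite, these are \'etale local systems. So $\Gamma$
acts on $M(O)$, functorially in $O$. If $O$ is a domain and
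$x\in M(O)$, we let $x_\eta$ be the induced point with values in an
algebraic closure of the fraction field.

\begin{lemma}\label{galois}
Let $O$ be a complete discrete valuation ring with finite residue field,
of either characteristic. Then $x_\eta\sim_n(\sigma x)_\eta$ for all
$x\in M(O)$, $\sigma\in\Gamma$ and $n\ge2$.
\end{lemma}

\proof The construction $\Phi$ can be carried out in the \'etale derived
categories with coefficients in $O$. The comparison functor to the
euclidean topology is fully faithful and commutes with all our
operations. This is Artin's comparison theorem modulo the powers of
$\m$, followed by passage to the limit ([B-B-D], 6.1.2, where the
characteristic of $O$ plays no role).

Now $\sigma$ gives automorphisms of all the schemes in question,
compatible with the morphisms between them. Transport of structure takes
$\Phi(L)$ to $\Phi(\sigma L)$. Both this functor and the comparison
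functor are pullbacks along morphisms of sites, so they induce
quasi-isomorphisms of derived endomorphism algebras. It remains to
extend scalars from $O$.

\medskip
Let $\F$ be a finite field of characteristic $\ell$, let $W$ be its ring
of Witt vectors, and let $z\in M(\F)$. Let $\wh\cO_z$ be the completed
local ring of $M\otimes W$ at $z$. Since $M(\F)$ is finite, $\Gamma$
fixes $z$ after a finite extension of $K$. It then acts on $\wh\cO_z$ by
$W$-automorphisms.

\begin{proposition}\label{drinfeld}
{\rm (Drinfeld [Dr], Lemma 2.3)} Let $\ell\ne2$. There is a finitely
generated ring $D$ with fraction field $K$ such that the action on
$\wh\cO_z$ factors through $\pi_1(\spec D)$, and has the following
property. If $\varphi$ is the automorphism given by a Frobenius element
at any closed point of $\spec D$, then for every $a\ge1$ the fixed
scheme of $\varphi^a$ is finite over $W$.
\end{proposition}

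The statement in [Dr] is for one factor of $M$, and passes at once to
the product. It is derived there from the following conjecture of de
Jong. Let $Y$ be a geometrically irreducible normal variety over a
finite field of characteristic different from $\ell$. Let
$\rho:\pi_1(Y)\to GL_r(\F[[t]])$ be continuous, with reduction
absolutely irreducible on the geometric fundamental group. Then on that
group $\rho$ is conjugate to its reduction.

De Jong [dJ] proved this for $r\le2$. Gaitsgory [G] proved it for
$\ell\ne2$, treating $\ell>2r$ in the body of his paper and the other
odd primes in its Appendix A. Our results in characteristic zero use
only large $\ell$.

\subsection{Automorphisms with isolated periodic points}

\begin{lemma}\label{integral}
Let $\F$ be a finite field and let $\varphi$ be an $\F$-automorphism of
$O=\F[[x_1,\ldots,x_d]]$. Suppose that the fixed scheme of $\varphi^a$
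is finite for every $a\ge1$. Then every $g\in O$ with $\varphi(g)=g$
lies in $\F$.
\end{lemma}

\proof The ideal $I_a$ of the fixed scheme of $\varphi^a$ is generated
by the $d$ elements $\delta_i=\varphi^a(x_i)-x_i$. It has finite
colength, so these form a regular sequence. Hence they are a basis of
$I_a/I_a^2$ over $O/I_a$. Taylor's formula gives
$$0=\varphi^a(g)-g\equiv
\sum_i\frac{\partial g}{\partial x_i}\,\delta_i \pmod{I_a^2}.$$
Therefore $\partial g/\partial x_i\in I_a$ for all $i$ and $a$.

For each $N$ the ring $O/\m^N$ is finite, so some $\varphi^a$ acts
trivially on it, and then $I_a\subset\m^N$. It follows that all the
partial derivatives of $g$ vanish. As $\F$ is perfect, $g=h^\ell$ for a
unique $h\in O$, where $\ell={\rm char}\,\F$. By uniqueness,
$\varphi(h)=h$. Repeating the argument shows that $g$ is an
$\ell^e$-th power for every $e$, hence a constant.

\subsection{Finiteness of the set of classes}

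\begin{theorem}\label{relation}
Let $\sim$ be an equivalence relation on the geometric points of $M$,
defined by a constructible subset of $M\times_\Z M$. Suppose that
$x_\eta\sim(\sigma x)_\eta$ for every finite field $\F$, every
$x\in M(\F[[t]])$ and every $\sigma\in\Gamma$. Then there is an integer
$N$ such that for every $k$ with ${\rm char}\,k\ne2$, the set $M(k)$ has
at most $N$ classes. Each class meets $M(k_0)$.
\end{theorem}

\proof If the classes of finitely many points of $M(k_0)$ cover
$M(k_0)$, then by constructibility they cover $M(k)$. So we may take
$k=k_0$.

\medskip
{\it Step 1: $k=\ov\F_\ell$ with $\ell$ odd.}
By elimination of imaginaries for algebraically closed fields ([Ma],
section 3.2), there is a map $f:M(k)\to k^b$ with constructible graph
whose fibers are the classes. After raising its coordinates to a power
of $\ell$, we may assume that $f$ is regular on each piece of a finite
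partition of $M_k$ into locally closed subvarieties. The same formulas
define a map constant on classes over every algebraically closed
extension of $k$. We show that each coordinate $g$ of $f$ has finite
image.

Suppose not. For each finite set $\Theta\subset k$, the constructible
set $Y_\Theta=\{g\notin\Theta\}$ is then nonempty. Choose $\Theta$ so
that the closure of $Y=Y_\Theta$ is minimal. There is an open
$V\subset M_k$ such that $S=Y\cap V$ is closed in $V$, irreducible and
nonsingular, and $g$ is regular on $S$. The function $g$ is not constant
on $S$. Otherwise, adding its value to $\Theta$ would give a smaller
closure.

Choose $z\in S(k)$, and a finite field $\F\subset k$ over which $z$,
$V$, $S$, $g$ and the elements of $\Theta$ are defined. The completed
local ring of $S$ at $z$ is a quotient
$$O=\F[[x_1,\ldots,x_d]]=(\wh\cO_z/\ell)/J.$$
Extend $K$ and take $\varphi$ as in proposition \ref{drinfeld}.

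By an arc we mean a local $\F$-homomorphism
$\alpha:\wh\cO_z/\ell\to\F'[[t]]$, with $\F'\subset k$ finite. The
point $\alpha_\eta$ lies in $V$. So $\alpha$ factors through $O$ if and
only if $g(\alpha_\eta)\notin\Theta$. By hypothesis
$$g((\alpha\circ\varphi)_\eta)=g(\alpha_\eta).$$
Hence if $\alpha$ factors through $O$, then so does
$\alpha\circ\varphi$.

An element of $O$ killed by all arcs is zero, as one sees by evaluating
its leading form. Therefore $\varphi(J)\subset J$, and equality holds
because the ring is noetherian. So $\varphi$ induces an automorphism of
$O$. For the same reason, the displayed equation gives $\varphi(g)=g$ in
$O$. All powers of $\varphi$ have finite fixed schemes on $O$, so lemma
\ref{integral} shows that $g$ is constant on $S$. This contradiction
proves that $M(\ov\F_\ell)$ has finitely many classes.

\medskip
{\it Step 2: $k=\ov\Q$.}
Let $S\subset M_k$ be an irreducible subvariety. Spread it out, with
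geometrically irreducible fibers, over a localization of a ring of
integers. By step 1, one class is dense in each geometric fiber of odd
characteristic. So the relation is dense in almost all closed fibers of
$S\times S$. Being constructible, it is dense in the generic fiber.
Hence one class contains a dense open subset of $S$. By noetherian
induction, $M(\ov\Q)$ has finitely many classes.

\medskip
{\it Step 3: the uniform bound.}
Spread out representatives of these classes to sections of $M$ over a
localization of a ring of integers. The union of the classes of these
sections is constructible and contains the generic fiber, so it contains
almost all fibers. Step 1 applies to the finitely many odd primes that
remain.

\section{Local types over an arbitrary field}

We can now prove the main theorem. By example \ref{ic}, it contains
statement (A) of the introduction.

\begin{theorem}\label{main}
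Let $\Phi$ be a construction on irreducible local systems of fixed
ranks. Let $k$ be algebraically closed with ${\rm char}\,k\ne2$, and let
$P=\Phi(L)$ where $L$ varies over $M(k)$.

(1) For each $n$, the dg algebras $\RHom(P,P)$ have finitely many
$n$-types, and their number is bounded independently of $k$. In
particular this holds for the isomorphism classes of the graded algebras
$\Ext^*(P,P)$.

(2) The versal rings $R(P)$ fall into finitely many isomorphism classes.

(3) Every type in (1) and every ring in (2) already occurs for some
$L\in M(k_0)$. Each $\RHom(P,P)$ has a minimal model defined over $k_0$.
\end{theorem}

\proof By proposition \ref{constr} and lemma \ref{galois}, theorem
\ref{relation} applies to $\sim_n$. This gives (1) and the corresponding
part of (3).

For the versal rings, let $S\subset\wt M_{k_0}$ be an irreducible
subvariety. By noetherian induction, it is enough to find
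$s_1\in S(k_0)$ and a dense open subset of $S$ at all of whose geometric
points $R_x$ is isomorphic to the scalar extension of $R_{s_1}$. Shrink
$S$ so that lemma \ref{family} applies. Formula (\ref{slice}), applied
to $B$, gives a scheme $Z\to S$ of finite type with a zero section. The
completed local ring of the fiber $Z_x$ at $0$ is $R_x$.

We use the following observation twice. Let $k_1\supset k_0$ be
algebraically closed, let $s\in S(k_1)$, and let $\xi$ be a geometric
generic point of $S_{k_1}$.

\smallskip
$(*)$ {\it If $R_\xi\cong R_s$ over $k(\xi)$, then $R_x\cong R_s$ over
$k(x)$ for all geometric points $x$ of a dense open subset of
$S_{k_1}$.}

\smallskip
Indeed, by Artin approximation ([A], Corollary 2.6), the pointed schemes
$Z_\xi$ and $Z_s\otimes k(\xi)$ have a common pointed \'etale
neighbourhood. This is a diagram of finite type, so it spreads out over
a variety which dominates $S_{k_1}$.

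First let $s$ be a geometric generic point of $S$, and $k_1$ its field.
By (1), the $n$-type is constant on a dense open subset $S_n\subset S$.
Both $s$ and $\xi$ lie in every $S_n$, so $R_\xi\cong R_s$ by lemma
\ref{ml}. The open set given by $(*)$ contains a point $s_1\in S(k_0)$,
since such points are dense in $S_{k_1}$. By lemma \ref{ml}(3), the
hypothesis of $(*)$ now holds for the field $k_0$ and the point $s_1$.
Its conclusion is what we needed.

Finally, let $m$ be a minimal model of $\RHom(P,P)$. The orbit of each
$m^{\le n}$ has a $k_0$-point. The truncation maps between these orbits
are surjective and defined over $k_0$, so we can choose $k_0$-points
compatibly for all $n$. They define an $A_\infty$-structure over $k_0$,
which is isomorphic to $m$ over $k$ by lemma \ref{ml}(1).

\rem The condition ${\rm char}\,k\ne2$ enters only through de Jong's
conjecture. It can therefore be dropped when all $r_i\le2$. The
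irreducibility of the $L_i$ cannot be dropped. The free group of rank
two is strictly wild, so every finite dimensional algebra is the
endomorphism algebra of some local system on the projective line minus
three points.

\section{Local types in characteristic zero}

In this section ${\rm char}\,k=0$, and
$\Phi(L)=\bigoplus_i\IC(\ov{U_i},L_i)$ as in example \ref{ic}. We show
that the dg algebras carry a grading, and use it to pass from $n$-types
to quasi-isomorphism classes.

\subsection{Weights}

Call a one parameter subgroup of $GL(H)$ {\bf positive} if for every $j$
its weights on $H^j$ are at least $j$. For a minimal model $m$, let
$\Aut_n(m)\subset G_n$ be the stabilizer of $m^{\le n}$.

\begin{lemma}\label{positive}
For every $x\in M(k)$ and every $n$, the image of $\Aut_n(m_x)$ in
$GL(H)$ contains a positive one parameter subgroup.
\end{lemma}

\proof The assertion depends only on the $n$-type, and is insensitive to
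extension of algebraically closed fields. By theorem \ref{main} we may
assume $x\in M(\Lambda)$, where $\Lambda$ is a localization of a ring of
integers, \'etale over $\Z$. We follow [Dr], 2.6--2.9, to find a point
fixed by Frobenius in the class of $x$.

This class is a constructible subset $Y\subset M_\Lambda$. Choose an
open $V$ such that $S=Y\cap V$ is nonempty, closed in $V$, and smooth
over $\Lambda$. Take a closed point $z\in S$ of residue characteristic
$\ell>2\max r_i$. The completed local ring of $S$ at $z$ is a quotient
$W[[x_1,\ldots,x_d]]$ of $\wh\cO_z$. Its $W$-points separate its
elements, and by lemma \ref{galois} they are permuted by the stabilizer
of $z$ in $\Gamma$. So this quotient is stable under that group.

Extend the local systems given by $z$ by zero to $X$, and take the
simple constituents of their perverse cohomology sheaves. After
extending $K$ and localizing the ring $D$ of proposition \ref{drinfeld},
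the variety $X$ and these finitely many sheaves have a very good model
over $D$, in the sense of section 4 of [Dr]. Let $\varphi$ be a
Frobenius element at a closed point of $\spec D$, with residue field
$\F_q$.

The fixed scheme of $\varphi$ in $\spec W[[x_1,\ldots,x_d]]$ is
nonempty, finite over $W$, and defined by $d$ equations. Hence it has a
point $y$ of characteristic zero. Thus $y\sim_nx$, and the simple
summands of the $\ov\Q_\ell$-perverse sheaf $P$ given by $y$ are fixed
by $\varphi$.

These summands have lattices whose reductions involve only the
constituents chosen above. The very good model therefore specializes
them, equivariantly and without changing $\RHom$, to Frobenius invariant
simple perverse sheaves on $X_{\ov\F_q}$ ([Dr], section 4, and [B-B-D],
6.1.9--6.1.10). By Lafforgue's theorem ([L], Corollary VII.8) their
Frobenius structures can be chosen pure of weight $0$.

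Geometric Frobenius then gives an automorphism of the minimal model
$m_y$. Let $F\in GL(H)$ be its linear part. The eigenvalues of $F$ on
$H^j=\Ext^j(P,P)$ are Weil numbers of integral weight at least $j$
([B-B-D], 5.1.14--5.1.15).

The image of $\Aut_n(m_y)$ is a closed subgroup containing $F$. So it
contains the Zariski closure of the group generated by the semisimple
part of $F$. This closure is diagonalizable, and its character group is
the subgroup of $\ov\Q_\ell^\times$ generated by the eigenvalues. The
weight is a homomorphism from that group to $\Z$, and it defines the
required one parameter subgroup.

\begin{proposition}\label{graded}
Every $A_x$ has a minimal model which is invariant under a positive one
parameter subgroup $w$ of $GL(H)$.
\end{proposition}

\proof For $N\ge n$ the images of $\Aut_N(m_x)$ in $G_n$ stabilize to a
closed subgroup $J_n$. By lemma \ref{positive}, $J_1$ contains a
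positive $w$. The maps $J_{n+1}\to J_n$ are surjective with unipotent
kernels, so $w$ lifts compatibly to all the $J_n$. This gives an action
of $\mathbb{G}_m$ on the tensor coalgebra which commutes with $m_x$. By
complete reducibility there is an equivariant projection of the
coalgebra onto $H[1]$. The coalgebra automorphism defined by this
projection conjugates the action into the linear action of $w$, and
carries $m_x$ to the required model.

\subsection{Finiteness of the dg algebras}

For a semisimple perverse sheaf $P$, let $\langle P\rangle$ be the
abelian category of perverse sheaves all of whose composition factors
occur in $P$.

\begin{theorem}\label{zero}
Let $X$ be a complex variety with an algebraic Whitney stratification,
let ${\rm char}\,k=0$, and let $P$ vary over the semisimple perverse
sheaves of bounded rank.

(1) The dg algebras $\RHom(P,P)$ fall into finitely many
quasi-isomorphism classes, each of which occurs for a $P$ defined over
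$\ov\Q$.

(2) The pairs $(\langle P\rangle,P)$ fall into finitely many classes
under $k$-linear equivalence.

(3) Each $\langle P\rangle$ is the category of finite dimensional
nilpotent representations of a finite quiver with finitely many
relations. The arrows can be given positive weights for which the
relations are homogeneous.
\end{theorem}

\proof Let $S\subset\wt M_{\ov\Q}$ be an irreducible subvariety to which
lemma \ref{family} applies, and let $\xi$ be a geometric generic point.
By proposition \ref{graded}, $m_\xi$ is isomorphic to a model $m$
invariant under a positive $w$. Choose $c\ge0$ such that the weights on
$H^j$ lie in $[j,\,j+c]$ for all $j$.

Consider any map $H^{\otimes j}\to H$ of degree $2-j$. An input of
degree $e$ has weights at least $e$, while the output has weights at
most $e+2-j+c$. So for $j>c+2$, every such map strictly lowers weights.
This has two consequences. First, $m_j=0$ for $j>c+2$. Second, if $m'$
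agrees with $m$ in arities at most $c+2$, then
\begin{equation}\label{limit}
\lim_{t\to\infty}w(t)\cdot(m')^{\le n}=m^{\le n}
\quad\mbox{for all } n.
\end{equation}

Let $S_n\subset S$ be a dense open subset on which the $n$-type is
constant, and let $x$ be a geometric point of $S_{c+2}$. We compare
$m_x$ and $m$ over a common field. For every $n$, the set $S_n$ maps
into the orbit of $m^{\le n}$, so $m_x^{\le n}$ lies in the closure of
that orbit. On the other hand $m_x$ is isomorphic to some $m'$ as above,
so by (\ref{limit}) the tuple $m^{\le n}$ lies in the closure of the
orbit of $m_x^{\le n}$. Orbits are locally closed, hence these two
orbits coincide. By lemma \ref{ml}, the $m_x$ for $x\in S_{c+2}(k)$ are
all isomorphic. Noetherian induction gives (1).

The thick subcategory generated by $P$ is equivalent to the category of
perfect $A(P)$-modules, with $P$ going to the free module. Inside it,
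$\langle P\rangle$ is the closure under extensions of the summands of
$P$. So (2) follows from (1).

For (3) we may assume that the simple summands of $P$ are distinct. Then
$H^0$ is a product of copies of $k$. It has weight zero, since elements
of positive weight are nilpotent. We may take the graded minimal model
to be strictly unital and linear over $H^0$. The category of iterated
extensions is then that of the finite dimensional nilpotent modules over
the tensor algebra of $(H^1)^*$ over $H^0$, modulo the image of
$(H^2)^*$ under the dual of $\sum_jm_j$ ([Ke], section 7, and [Se]).
This sum is finite and homogeneous, and the weights on $H^1$ are
positive.

\rem For $X$ nonsingular and $k=\C$, the Riemann-Hilbert correspondence
turns this into statement (B) on regular holonomic $\D$-modules. We do
not know whether (1) holds in positive characteristic, where we have
only theorem \ref{main}.

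\section{Singularities of the moduli}

Section 6.1 treats the moduli of complex perverse sheaves, and section
6.2 treats representations of fundamental groups in any characteristic
other than $2$.

\subsection{Moduli of perverse sheaves}

Let $\cP$ be the moduli scheme of complex perverse sheaves of a fixed
numerical type, constructed in section 6 of [N] for a divisor with
normal crossings. It is the affine quotient of a scheme of
representations of a quiver with relations. The argument below applies
equally to any quiver description, for any stratification, in which the
dimension vector bounds the rank.

\begin{theorem}\label{moduli}
(1) The analytic germs of $\cP$ at its points fall into finitely many
isomorphism classes.

(2) Each is the germ of a weighted homogeneous cone at its vertex.

(3) The points with a given germ form a locally closed analytic
submanifold. Near each of its points, $\cP$ is the product of this
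submanifold with a transversal germ.
\end{theorem}

\proof A point of $\cP$ is a semisimple perverse sheaf $P$. By Luna's
slice theorem, the completed local ring there is the ring of
$\Aut(P)$-invariants on the equivariant versal deformation of $P$. The
latter is the completion at $0$ of the scheme of representations of the
quiver with relations which describes $\langle P\rangle$, the dimension
vector being given by the multiplicities in $P$. So the completed local
ring depends only on the pair $(\langle P\rangle,P)$, and by theorem
\ref{zero}(2) there are finitely many such rings.

By theorem \ref{zero}(3), this scheme of representations has a
$\mathbb{G}_m$-action with positive weights, commuting with $\Aut(P)$.
So each of these rings is the completion of a positively graded algebra.
Formally isomorphic algebraic germs are analytically isomorphic by [A],
which gives (1) and (2).

For any complex space, reduced or not, the locus of points with a given
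germ is a submanifold along which the space is locally a product. This
is the theorem of Hauser and M\"uller [H-M], due to Ephraim in the
reduced case. It gives (3).

\rem By section 7 of [N], the Riemann-Hilbert morphism is a local
isomorphism at those stable pre-$\D$-modules with good residual
eigenvalues whose perverse sheaf is simple. The theorem therefore also
describes the moduli of pre-$\D$-modules at these points.

\subsection{Representations of fundamental groups}

\begin{proposition}\label{groups}
Let $X$ be a connected normal complex variety and let
${\rm char}\,k\ne2$. Then the completed local rings of the $k$-scheme
$\Hom(\pi_1(X),GL_r)$ at semisimple representations fall into finitely
many isomorphism classes. So do the versal deformation rings of these
representations.
\end{proposition}

\proof Let $j:U\to X$ be the nonsingular locus. By normality,
$\pi_1(U)\to\pi_1(X)$ is surjective, and every local system $L$ on $X$
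equals $\tau_{\le0}Rj_*j^*L$. So the semisimple local systems of rank
$r$ on $X$ are among the values of finitely many constructions. Theorem
\ref{main}(2) applies to their versal rings $R(L)$. The completed local
ring of the representation scheme is a power series ring over $R(L)$ in
at most $r^2$ variables.

\medskip
The next example shows that this restriction on a group is not visible
in its complex representations.

\begin{example}\rm
Let $\ell$ be odd, let
$$\Lambda=\F_\ell[x,y,t]/(xy(x-y)(x-ty)),$$
and let $\pi$ be the Steinberg group $St_4(\Lambda)$. It is finitely
presented [K-Mc]. For any homomorphism from $\pi$, the commutator
relations show that the elements of $\Lambda$ killed in a root subgroup
form an ideal $I$, independent of the root. Root subgroups have exponent
$\ell$, so their images in $GL_r(\C)$ are finite. Hence every complex
representation factors through some $St_4(\Lambda/I)$ with $\Lambda/I$
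finite, and so has finite image.

Now let $\rho:\pi\to SL_4(\Lambda/\m)$ be the standard representation at
a maximal ideal $\m$. A deformation of $\rho$ over a finite local ring
again factors through some $St_4(\Lambda/I)$ with $\Lambda/I$ finite.
This group is a product over the local factors of $\Lambda/I$. The
factors away from $\m$, and the central kernel of $St_4\to SL_4$ at
$\m$, act by scalars congruent to $1$. Since $\pi$ is perfect, these
scalars are fourth roots of unity, hence trivial. The universal
deformation ring of the standard representation of $SL_4(O)$, for $O$ a
finite local ring of odd residue characteristic, is $O$ itself [Do].
Thus the deformation ring of $\rho$ is $\wh\Lambda_\m$.

At the point $(0,0,t_0)$ with $t_0\ne0,1$, the tangent cone of this ring
consists of four planes through a line, with cross ratio $t_0$. So
infinitely many isomorphism classes occur over $\ov\F_\ell$. By
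proposition \ref{groups}, $\pi$ is not the fundamental group of a normal
complex variety.
\end{example}

\section*{References} \addcontentsline{toc}{section}{References}
\setlength{\parindent}{0pt}\setlength{\parskip}{4pt}

[A] Artin, M. : Algebraic approximation of structures over complete
local rings. Publ. Math. I.H.E.S. 36 (1969) 23-58.

[B-B-D] Beilinson, A., Bernstein, J. and Deligne, P. : Faisceaux
pervers. Ast\'erisque 100 (1982).

[B-B-T] Bakker, B., Brunebarbe, Y. and Tsimerman, J. : The linear
Shafarevich conjecture for quasiprojective varieties and algebraicity of
Shafarevich morphisms. arXiv:2408.16441.

[B-W] Budur, N. and Wang, B. : Absolute sets and the Decomposition
Theorem. arXiv:1702.06267.

[dJ] de Jong, A. J. : A conjecture on arithmetic fundamental groups.
Israel J. Math. 121 (2001) 61-84.

[Do] Dorobisz, K. : The inverse problem for universal deformation rings
and the special linear group. Trans. Amer. Math. Soc. 368 (2016).

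[Dr] Drinfeld, V. : On a conjecture of Kashiwara. Math. Res. Lett. 8
(2001) 713-728.

[E-K] Esnault, H. and Kerz, M. : Arithmetic subspaces of moduli spaces
of rank one local systems. arXiv:1902.02961.

[G] Gaitsgory, D. : On de Jong's conjecture. Israel J. Math. 157 (2007)
155-191.

[G-M] Goldman, W. and Millson, J. : The deformation theory of
representations of fundamental groups of compact K\"ahler manifolds.
Publ. Math. I.H.E.S. 67 (1988) 43-96.

[G-M-V] Gelfand, S., MacPherson, R. and Vilonen, K. : Perverse sheaves
and quivers. Duke Math. J. 83 (1996) 621-643.

[H-M] Hauser, H. and M\"uller, G. : The trivial locus of an analytic map
germ. Ann. Inst. Fourier 39 (1989) 831-844.

[H-P-T] Haine, P., Porta, M. and Teyssier, J.-B. : The derived moduli of
perverse sheaves. arXiv:2606.27790.

[K-M] Kapovich, M. and Millson, J. : On representation varieties of
Artin groups, projective arrangements and the fundamental groups of
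smooth complex algebraic varieties. Publ. Math. I.H.E.S. 88 (1998) 5-95.

[K-Mc] Krsti\'c, S. and McCool, J. : Presenting
$GL_n(k\langle T\rangle)$. J. Pure Appl. Algebra 141 (1999) 175-183.

[K-S] Kashiwara, M. and Schapira, P. : {\sl Sheaves on manifolds}.
Springer, 1990.

[Ke] Keller, B. : Introduction to $A$-infinity algebras and modules.
Homology Homotopy Appl. 3 (2001) 1-35.

[L] Lafforgue, L. : Chtoucas de Drinfeld et correspondance de Langlands.
Invent. Math. 147 (2002) 1-241.

[La] Lampetti, E. : Good moduli for moduli of objects. arXiv:2510.23835.

[Li] Litt, D. : Arithmetic representations of fundamental groups II:
finiteness. arXiv:1809.03524.

[Ma] Marker, D. : {\sl Model theory: an introduction}. Springer, 2002.

[N] Nitsure, N. : Moduli of regular holonomic $\D$-modules with normal
crossing singularities. Preprint, March 1997; Duke Math. J. 99 (1999).

[N-S] Nitsure, N. and Sabbah, C. : Moduli of pre-$\D$-modules, perverse
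sheaves and the Riemann-Hilbert morphism I. Math. Ann. 306 (1996) 47-73.

[P] Pridham, J. P. : Weight decompositions on \'etale fundamental
groups. Amer. J. Math. 131 (2009) 869-891.

[S1] Simpson, C. : Higgs bundles and local systems. Publ. Math. I.H.E.S.
75 (1992) 5-95.

[S2] Simpson, C. : Moduli of representations of the fundamental group of
a smooth projective variety I, II. Publ. Math. I.H.E.S. 79 (1994)
47-129 and 80 (1994) 5-79.

[Se] Segal, E. : The $A_\infty$ deformation theory of a point and the
derived categories of local Calabi-Yaus. J. Algebra 320 (2008)
3232-3268.

\end{document}
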